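\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title{On minimal free splittings and the complexity of Whitehead's algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\newcommand{\w}{\mathbf w}
\newcommand{\CC}{\mathcal C}
\newcommand{\CN}{\mathcal N}
\newcommand{\CM}{\mathcal M}
\newcommand{\CE}{\mathcal E}
\def\phi{\varphi}

\begin{document}

\begin{abstract}
We prove that an $\Aut(F_N)$--orbit of cyclic words with minimal length $n$ contains at most $C(N)\,n^{2N-3}$ words of that length. The exponent is optimal. Hence Whitehead's algorithm runs in polynomial time in every fixed rank, which answers a question of Myasnikov and Shpilrain. We also show that automorphic equivalence in $F_N$ can be decided in quadratic time for every fixed $N$. Both results come from a description of the simplices of the free splitting complex that have least intersection with a given word.
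\end{abstract}

\maketitle

\section{Introduction}

The \emph{free splitting complex} $FS_N$ is one of the analogs, for $\Out(F_N)$, of the curve complex of a surface. Its vertices are the one-edge splittings of the free group $F_N$ over the trivial group, and a set of vertices spans a simplex if the splittings have a common refinement. Handel and Mosher~\cite{HM} proved that $FS_N$ is Gromov-hyperbolic, and Bestvina and Feighn~\cite{BF} proved the same for the free factor complex. Kapovich and Rafi~\cite{KR} derived the second result from the first by studying the simplices of $FS_N$ that correspond to free bases.

A conjugacy class $w$ defines a function on the vertices of $FS_N$, its translation length, which plays the role of the intersection number with a curve. The sum of this function over the simplex of a free basis is the cyclically reduced length of $w$ in that basis. The study of the bases minimizing this length goes back to Whitehead~\cite{Wh}. It later became the starting point for the proof that Outer space is contractible~\cite{CV}.

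Whitehead's purpose was to decide whether two elements of $F_N$, or two tuples of conjugacy classes, differ by an automorphism. His algorithm has two stages. The first one shortens both inputs, using a fixed finite set of automorphisms, until they have minimal length in their orbits. This takes quadratic time. The second one lists all the words of minimal length in the orbit of one input and looks for the other input among them. The obvious bound for the size of this list is exponential. Myasnikov and Shpilrain~\cite{MS} asked whether there is a polynomial bound, which would make the whole algorithm polynomial.

For $N=2$ this was proved in~\cite{MS}, and Khan~\cite{Kh1} obtained the sharp bound; see also~\cite{Kh2} for the geometry of the orbit graphs in rank two. In higher rank, Kapovich, Schupp and Shpilrain~\cite{KSS} showed that the algorithm is fast on generic inputs. The closest earlier result is due to Lee~\cite{L1,L2}. She proved a bound of degree $2N-3$ for the number of minimal cyclic words, assuming that no two generators occur in the word the same number of times. To our knowledge, no polynomial time algorithm for automorphic equivalence was known for any $N\ge 3$.

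We prove:

\begin{thm}\label{thm:A}
For every $N\ge 2$ there is $C>0$ with the following property. Let $\w$ be a finite tuple of nontrivial conjugacy classes in $F_N$, and let $n$ be the least total length of a tuple in the orbit $\Aut(F_N)\w$. Then this orbit contains at most $Cn^{2N-3}$ tuples of total length $n$. In particular, Whitehead's algorithm for $F_N$ runs in polynomial time.
\end{thm}

The exponent cannot be lowered, see~\cite{L2} or Remark~\ref{rem:sharp}. However, it is not necessary to list all the minimal words, and the dependence of the exponent on the rank can then be removed.

\begin{thm}\label{thm:B}
For every $N\ge 2$ there is an algorithm which, given two tuples of conjugacy classes in $F_N$ of total length at most $n$, decides in time $O(n^2)$ whether some automorphism takes one to the other.
\end{thm}

Two elements of $F_N$ differ by an automorphism exactly when their conjugacy classes do, so Theorem~\ref{thm:B} also applies to elements.

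To prove these theorems we view an edge of a free splitting as a cut of $\partial F_N$, whose weight is the number of axes of $\w$ that it severs. We first show (Proposition~\ref{prop:taut}) that every minimal basis is a face of a \emph{taut} simplex, one that contains a lightest cut between any two points of $\partial F_N$. The edges of weight at least $k$ in a taut simplex carry a system of free factors that depends only on $\w$ and $k$. We then rebuild the simplex one weight at a time, starting with the heaviest edges. Each step involves two choices. The first is a splitting of a free factor relative to the heavier ones. Here all the freedom comes from arcs on a surface whose mapping classes preserve $\w$, so up to symmetry there are boundedly many possibilities (Proposition~\ref{prop:skel}). The second is the choice of the points where the new edges are attached to the heavier ones. These points range over a convex polyhedron which, up to symmetry, has diameter $O(n)$ (Proposition~\ref{prop:poly}). Counting the cells of these polyhedra gives Theorem~\ref{thm:A}, and moving to their corners gives Theorem~\ref{thm:B}.

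Several of the underlying ideas have appeared before. Ordering the letters by frequency is the basis of Lee's work. Minimum cuts were used for the first stage of Whitehead's algorithm in~\cite{RVW}, and for the study of line patterns in~\cite{CM}. Taut simplices are versions of the trees of Gomory--Hu~\cite{GH} and Dicks--Dunwoody~\cite{DD}. Sections~\ref{sect:skel} and~\ref{sect:feet} are equivariant counterparts of two facts about finite graphs: crossing minimum cuts are arranged in cycles~\cite{DKL}, and a non-terminal vertex can only move along a path of minimum cuts~\cite{DV}.

\section{Cuts and free splittings}

\begin{conv}
We fix $F=F_N$ with $N\ge 2$ and a tuple $\w=(w_1,\dots,w_m)$ of nontrivial conjugacy classes. Let $n$ be the minimum of the total length of $\w$ over all free bases. A basis realizing it is \emph{minimal}. Let $G\le \Aut(F)$ be the subgroup fixing every class $w_i$. The letter $C$ denotes constants depending only on $N$, and \emph{bounded} means bounded by such a constant.
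\end{conv}

\begin{defn}[Lines and cuts]
Choose a representative of each $w_i$. A \emph{line} is a coset $g\langle w_i\rangle$, labelled by $i$, and its \emph{endpoints} are $gw_i^{\pm\infty}\in\partial F$. A line \emph{lies in} a set if both its endpoints do.

A \emph{cut} is a clopen subset of $\partial F$. For disjoint cuts $P,Q$ let $c(P,Q)$ be the (finite) number of lines joining $P$ to $Q$. The \emph{weight} of $P$ is $c(P)=c(P,P^c)$. We say that $P$ \emph{splits} a set if both $P$ and $P^c$ meet that set. For $\xi\ne\eta$ in $\partial F$ let $\kappa(\xi,\eta)$ be the least weight of a cut splitting $\{\xi,\eta\}$.
\end{defn}

Two cuts $P,Q$ have four \emph{corners}, which form two \emph{opposite} pairs: $P\cap Q$, $(P\cup Q)^c$ and $P\setminus Q$, $Q\setminus P$. If $X,X'$ is one opposite pair and $Y,Y'$ is the other, then counting lines gives
\begin{equation}\label{eq:sub}
c(P)+c(Q)=c(X)+c(X')+2c(Y,Y').
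\end{equation}
The cuts $P,Q$ are \emph{nested} if one of the corners is empty.

A \emph{free splitting} is a minimal simplicial $F$--tree with trivial edge stabilizers and no vertices of degree two. It has at most $3N-3$ orbits of edges and defines a simplex of $FS_N$. Every edge divides $\partial F$ into two cuts, its \emph{half-spaces}. It is standard that this identifies free splittings with the $F$--invariant nested families of proper nonempty cuts that are closed under complementation (see~\cite[Chapter~II]{DD}). Nested families will always be assumed closed under complementation.

The \emph{directions} at a vertex $v$ are the half-spaces, pointing away from $v$, of the edges at $v$. If $F_v$ is the stabilizer of $v$, then $\partial F$ is the disjoint union of $\partial F_v$ and the directions at $v$. A cut splits only finitely many of these directions.

The weight of an edge is the weight of its half-spaces. If the action on $S$ is free, then $\w$ is represented by immersed loops in the graph $S/F$, and the weight of an edge is the number of times they cross its image.

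\section{Minimal bases and taut trees}

\begin{defn}[Taut tree]
A free splitting $S$ with trivial vertex stabilizers is \emph{taut} if:
\begin{enumerate}
\item[(T1)] Any two points $\xi\ne\eta$ of $\partial F$ are separated by an edge of $S$ of weight $\kappa(\xi,\eta)$.
\item[(T2)] Every edge of $S$ has weight $\kappa(\xi,\eta)$ for some $\xi,\eta$ that it separates.
\end{enumerate}
\end{defn}

Since $\kappa\le n$, all the edges of a taut tree have weight at most $n$.

Let $T$ be the Cayley tree of a minimal basis. For a basis element $x$ let $c(x)$ be the weight of the edges labelled $x$. A cut $P$ is \emph{supported} on a finite subtree $K\subseteq T$ if it is a union of the outer half-spaces of edges leaving $K$. In this case let $\theta_x(P)$ be the number of these edges with label $x$ minus the number with label $x^{-1}$. This does not change when $K$ is enlarged. Thus $\theta_x$ is well defined and additive, and $\theta_x(\partial F)=0$. On a half-space of a $y$--edge it equals $\pm1$ if $y=x$ and $0$ otherwise.

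\begin{lem}\label{lem:hom}
If $\theta_x(P)\ne0$ then $c(P)\ge c(x)$.
\end{lem}

\begin{proof}
We use induction on the size of $K$. If $K$ is a vertex, then $P$ contains exactly one of the directions $x^{\pm1}$. Blow up the rose $T/F$ along $P$ and collapse the edge $x$. This gives a rose of total weight $n-c(x)+c(P)$, and the claim follows from minimality.

Otherwise let $v$ be a leaf of $K$. Let $y^{\pm 1}$ be the label of the edge of $K$ at $v$, and let $E$ be the half-space of this edge on the side of $v$. Put
\begin{equation}\label{eq:corners}
U=E\cap P,\qquad V=E\setminus P,\qquad U'=P\setminus E,\qquad V'=(E\cup P)^c.
\end{equation}
These corners are supported on $\{v\}$ or on $K\setminus\{v\}$, so the lemma holds for them. By additivity,
\begin{multline*}
\theta_x(V)\theta_y(U')+\theta_y(V)\theta_x(U')-\theta_x(U)\theta_y(V')-\theta_y(U)\theta_x(V')\\
=\theta_x(P)\theta_y(E)+\theta_y(P)\theta_x(E).
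\end{multline*}
The right side is $\pm\theta_x(P)$ or $\pm2\theta_x(P)$, so it is nonzero. Hence in some opposite pair one corner has $\theta_x\ne0$ and the other has $\theta_y\neq0$. Now \eqref{eq:sub} gives $c(x)+c(y)\le c(P)+c(y)$.
\end{proof}

\begin{prop}\label{prop:taut}
The Cayley tree $T$ of a minimal basis is a collapse of a taut tree.
\end{prop}

\begin{proof}
We first show that $\kappa(\xi,\eta)$ is always realized by a cut supported on one vertex. Let $P$ realize it, with $K$ as small as possible. Suppose that $K$ is not a vertex, and use the notation \eqref{eq:corners}. One of $U,V$ has $\theta_y\ne0$, and hence has weight at least $c(E)$. By \eqref{eq:sub}, one of $U',V'$ has weight at most $c(P)$. In the same way, one of $U,V$ has weight at most $c(P)$.

If $\xi,\eta$ are on the same side of $E$, then both corners on that side separate them, contrary to the choice of $P$. So $E$ separates them, and they lie in opposite corners. By the choice of $P$, these two corners and $E$ have weight greater than $c(P)$. The other two corners then have weight at most $c(P)<c(E)$, so $\theta_y$ vanishes on them. Hence $\theta_y\neq 0$ on the corners containing $\xi$ and $\eta$. Their weights add up to at least $2c(E)>c(P)+c(E)$, contradicting \eqref{eq:sub}.

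Consider the Whitehead graph, whose vertices are the $2N$ directions at a vertex of $T$ and whose edges are the lines joining them. By the Gomory--Hu theorem~\cite{GH}, a finite graph has a nested family of vertex sets containing a minimum cut for every pair of vertices. Add the $F$--translates of such a family to the half-spaces of $T$. The resulting refinement of $T$ satisfies (T1). Now collapse all its edges that violate (T2). No edge of $T$ is lost. Indeed, a one-vertex cut separating $x^{-\infty}$ from $x^{+\infty}$ has $\theta_x\ne0$, so $\kappa(x^{-\infty},x^{+\infty})=c(x)$.
\end{proof}

\begin{defn}[Blocks and feet]
Let $S$ be taut and let $k\ge0$. Let $S_{\ge k}$ be the union of the closed edges of weight at least $k$. The stabilizer $A$ of a component of $S_{\ge k}$ is called a \emph{$k$--block}, and the component is denoted by $S_A$. A \emph{foot} of $A$ in $S$ is an edge with exactly one endpoint in $S_A$. We identify a foot with its half-space pointing away from $S_A$.
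\end{defn}

By (T2), $S_A$ is a union of bi-infinite geodesics. So $A$ is a nontrivial free factor and $S_A$ is its minimal subtree. By (T1), distinct points $\xi,\eta$ lie in the boundary of a common $k$--block if and only if $\kappa(\xi,\eta)\ge k$. Therefore \emph{the $k$--blocks do not depend on $S$}, and they are permuted by $G$. The set of weights of edges is the set of values of $\kappa$, so it does not depend on $S$ either. It has at most $3N-3$ elements.

The feet of $A$ partition $\partial F\setminus\partial A$. They have weight less than $k$, and $A$ acts on them freely with boundedly many orbits. A line with one endpoint in $\partial A$ lies in $\partial A$. The \emph{trace} of a cut $P$ on $\partial A$ is $P\cap\partial A$. We call $P$ \emph{saturated} if it splits no foot of $A$.

By (T2), each foot $p$ lies on a bi-infinite geodesic with no lighter edge. Let $\xi_p$ be the end of this geodesic in $p$, chosen $A$--equivariantly. By (T1), $\kappa(\xi_p,\eta)=c(p)$ for all $\eta\in\partial A$. Thus
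\begin{equation}\label{eq:foot}
c(X)\ge c(p)\quad\text{for every cut $X$ that contains $\xi_p$ and misses $\partial A$.}
\end{equation}

\begin{lem}\label{lem:sat}
For a cut $P$ let $P^*$ be the union of $P\cap\partial A$ and the feet $p$ with $\xi_p\in P$. Then $P^*$ is a saturated cut and $c(P^*)\le c(P)$.
\end{lem}

\begin{proof}
Only finitely many feet are split by $P$, and we treat them one at a time. If $\xi_p\in P$, then $c(P\cap p)\ge c(p)$ by \eqref{eq:foot}, so $c(P\cup p)\le c(P)$ by \eqref{eq:sub}. Otherwise apply the same argument to $P^c$.
\end{proof}

\section{Skeleta and surfaces}\label{sect:skel}

In this section $k\ge1$, and $A$ is a non-cyclic $k$--block that is not a $(k+1)$--block.

\begin{defn}[Skeleton]
A \emph{skeleton} of $A$ is a free splitting of $A$ whose half-spaces are traces of cuts of weight $k$, and whose nontrivial vertex stabilizers are the $(k+1)$--blocks contained in $A$.
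\end{defn}

A taut tree $S$ determines a skeleton: collapse the edges of $S_A$ of weight greater than $k$ and erase the vertices of degree two. We refer to these skeleta, for all $A$ as above, as the \emph{$k$--skeleta} of $S$.

Let $G_A$ be the group of all $\phi\in G$ that preserve $A$ and act as a conjugation on each $(k+1)$--block and on each $k$--block not conjugate to $A$.

\begin{prop}\label{prop:skel}
The following hold:
\begin{enumerate}
\item There are boundedly many $G_A$--orbits of skeleta of $A$.
\item Any two skeleta of $A$ are connected by a sequence of skeleta in which each step adds or removes one orbit of edges.
\end{enumerate}
\end{prop}

Fix a taut tree $S$. Call a cut \emph{essential} if it meets $\partial A$. Every cut that splits $\partial A$ has weight at least $k$. Let $\CC$ be the set of saturated cuts that split $\partial A$ and have weight exactly $k$. By Lemma~\ref{lem:sat}, each half-space of each skeleton is the trace of a member of $\CC$.

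Two members of $\CC$ \emph{cross} if all four corners are essential. A \emph{halving} of $E\in\CC$ is a partition $E=U\sqcup V$ with $U,V\in\CC$. Since $U$, $V$ and $E^c$ all have weight $k$, any two of them are then joined by exactly $k/2$ lines.

\begin{lem}\label{lem:uncross}
Let $P,Q,E\in\CC$.
\begin{enumerate}
\item If two opposite corners of $P,Q$ are essential, then both belong to $\CC$, and no line joins the other two corners.
\item If $Q$ crosses $E$, then $Q$ induces halvings of $E$ and of $E^c$. Half of the $k$ lines leaving $Q$ lie in $E$, and the other half lie in $E^c$.
\item All halvings of $E$ divide the lines leaving $E$ into the same two sets. If $(U,V)$ and $(U',V')$ are halvings in which $U$ and $U'$ receive the same set, then one of the traces of $U,U'$ contains the other.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{eq:sub}, and (2) follows from (1). For (3), note that $U,V,U',V'$ are all essential. So, after possibly exchanging $U'$ and $V'$, both $U\cap U'$ and $V\cap V'$ are essential. Applying (1) to $U,V'$ and to $V,U'$, we see that no line joins $E^c$ to $U\cap V'$ or to $V\cap U'$. This gives the first claim. If the last two sets were both essential, then by symmetry no line would join $E^c$ to $U\cap U'$ or to $V\cap V'$ either. This is impossible since $k\ge1$.
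\end{proof}

Let $\CN\subseteq\CC$ be an $A$--invariant nested family containing the half-spaces of the edges of weight $k$ in $S_A$. Since the members of $\CN$ are saturated, their $F$--translates are nested with each other and with the edges of $S$ outside $F\cdot S_A$. Together they define a free splitting $S_\CN$. In particular, $\CN$ has boundedly many orbits. The edges given by $\CN$ form an $A$--invariant subtree $\Sigma$ of $S_\CN$. The nontrivial stabilizers $A_v$ of its vertices are the $(k+1)$--blocks in $A$, and no member of $\CC$ splits $\partial A_v$. A direction at a vertex of $\Sigma$ is either a member of $\CN$, which is essential, or a foot of $A$, which is not.

\begin{lem}\label{lem:vertex}
Suppose that $Q\in\CC$ crosses no member of $\CN$. Then there is $Y\in\CC$ which is a finite union of directions at a vertex of $\Sigma$ and has the same trace as $Q$ or $Q^c$.
\end{lem}

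\begin{proof}
We may assume that the trace of $Q$ is not that of a member of $\CN$. Then every edge of $\Sigma$ has exactly one half-space whose trace is split by $Q$. Orient the edge towards it. There is no infinite directed ray, since the half-spaces along a ray shrink to a point. So there is a vertex $v$ at which $Q$ splits the trace of no direction. If $Q$ splits a direction $D$ at $v$, use Lemma~\ref{lem:uncross}(1) to replace $Q$ by whichever of $Q\cup D$, $Q\setminus D$ has the same trace. After finitely many steps no direction is split. Let $Y$ be a side of the resulting cut that misses $\partial A_v$.
\end{proof}

For the rest of this section $\CN$ is \emph{maximal}. Then, if $Y\in\CC$ is a finite union of directions at $v$ and is disjoint from $gY$ for all $g\in A_v\setminus\{1\}$, we must have $Y\in\CN$. In this case $Y$ or $Y^c$ is a single direction.

\begin{lem}\label{lem:chain}
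Let $A_v\ne1$, and let $Y\in\CC$ be a finite union of at least two directions at $v$. Then there are an essential direction $D$ and $g\in A_v\setminus\{1\}$ such that $D\cup gD\subseteq Y$ and $c(D,gD)=k/2$. Moreover, every essential direction in $Y$ has the form $g^jD$.
\end{lem}

\begin{proof}
Choose a minimal $Y_0\subseteq Y$ satisfying the assumptions. By maximality of $\CN$, the set $Y_0$ meets $gY_0$ for some $g\in A_v\setminus\{1\}$. Since $g$ acts freely on directions, $Y_0\setminus gY_0$ and $gY_0\setminus Y_0$ are essential. So $Y_0\setminus gY_0\in\CC$, and by minimality it is a single direction $D$. Hence $Y_0=D\cup gD\cup\dots\cup g^jD$ with $j\ge1$. Next, $Y_0\cap gY_0\in\CC$ by Lemma~\ref{lem:uncross}(1), so $j=1$. Thus $c(D,gD)=k/2$.

It follows that each line leaving $g^jD$ ends in $g^{j-1}D$ or $g^{j+1}D$. The directions $g^jD$ in $Y$ therefore contribute at least $k$ to $c(Y)$. The remaining part of $Y$ has weight zero, so it is not essential.
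\end{proof}

Call an edge of $\Sigma$ \emph{flexible} if some member of $\CC$ crosses it, and \emph{rigid} otherwise. By Lemma~\ref{lem:uncross}, the $k$ lines through a flexible edge $e$ are canonically divided into two sets of size $k/2$, which we call the \emph{sides} of $e$. If $Q$ crosses $e$, then the lines of one side lie in $Q$ and those of the other side lie in $Q^c$.

\begin{lem}\label{lem:local}
Let $v$ be an endpoint of a flexible edge $e$. Then one of the following holds:
\begin{enumerate}
\item[(a)] The vertex $v$ has degree two in $\Sigma$, and the other edge $e'$ is flexible. The sides of $e$, the sides of $e'$ and the feet at $v$ can be colored in two colors so that each edge has one side of each color and no line through $v$ changes color. Every $Q\in\CC$ crossing $e$ contains sides of $e$ and $e'$ of the same color.
\item[(b)] The vertex $v$ has degree three in $\Sigma$, there are no feet at $v$, and each of the three turns at $v$ is taken by $k/2$ lines.
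\item[(c)] There is $g\in A_v\setminus\{1\}$ such that one side of $e$ continues into $ge$ and the other into $g^{-1}e$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $D_0$ be the direction of $e$ at $v$, put $E=D_0^c$, and let $Q$ cross $e$.

Suppose that $v$ has degree two. The edges $e,e'$ have the same traces, so $Q$ crosses $e'$. By Lemma~\ref{lem:uncross}(2), no line leaving $Q$ passes through $v$. Thus we can use $Q$ and $Q^c$ as the colors. Suppose that another crossing cut $Q'$ contains the same side of $e$ as $Q$, but the other side of $e'$. Let $X$ be the union of the feet at $v$ contained in $Q\cap Q'$. The lines leaving $X$ are exactly the lines of the common side of $e$. Then $D_0\cup X$ splits $\partial A$ and has weight $k/2$, a contradiction. This proves (a).

Now suppose that $v$ has degree at least three in $\Sigma$. Let $(U,V)$ be a halving of $E$ that splits a direction $D$ at $v$. The sets $U,V,D,E\setminus D$ are essential, so we may assume that $U\cap D$ and $V\setminus D$ are essential. By Lemma~\ref{lem:uncross}(1), $(U\cup D,V\setminus D)$ is again a halving. Repeating this, we get a halving $(U,V)$ that splits no direction at $v$. If $A_v=1$, then $U$ and $V$ are single directions by maximality of $\CN$, and (b) holds. Otherwise we may assume that $\partial A_v\subseteq V$, and (c) follows from Lemma~\ref{lem:chain} applied to $V^c=D_0\cup U$.
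\end{proof}

\begin{defn}[The surface $\Theta$]
Realize $S_\CN/F$ as a graph of spaces, with a point for each trivial vertex group and a rose for each nontrivial one. Thicken each flexible edge to a rectangle whose two long sides correspond to the two sides of the edge. Attach the ends of the rectangles according to Lemma~\ref{lem:local}.

In case (a), glue the two rectangles end to end, respecting the colors, and attach each foot to the long side of its color.

In case (b), replace the vertex by a disk. Attach the flexible edges along disjoint boundary arcs, so that each long side is next to the turn taken by its lines. Attach the rigid edges at distinct boundary points outside these arcs.

In case (c), take a new annulus and glue its \emph{inner} boundary circle to the loop $g$ in the vertex space. Attach the rectangle to the other circle, so that going around it in the direction of $g$ leads from the side that continues into $ge$ to the other side.

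The resulting space $X$ is homotopy equivalent to the graph of spaces, so $\pi_1X=F$. The rectangles, disks and annuli form a compact surface $\Theta$ of bounded complexity. It may be empty, disconnected or non-orientable.
\end{defn}

By construction, $\w$ is represented by loops in $X$ that avoid the interior of $\Theta$. The blocks mentioned in the definition of $G_A$ are also carried by the complement of this interior. So a homeomorphism of $\Theta$ fixing $\partial\Theta$ pointwise, extended by the identity to $X$, induces an element of $G_A$.

Let $\widetilde\Theta$ be the part of the preimage of $\Theta$ in the universal cover $\widetilde X$ that lies over $\Sigma$. Its components are simply connected. Remove from $\partial\widetilde\Theta$ the lifts of the inner circles and the attaching points of the rigid edges, and call the components of what remains \emph{gaps}. By an \emph{arc} we mean a properly embedded arc in $\widetilde\Theta$ joining two distinct gaps and avoiding the feet. An arc separates $\widetilde X$ and so defines a saturated cut, up to complement. On either side of the arc there is a rigid edge, a lift of an inner circle or an end of $\widetilde\Theta$, so this cut splits $\partial A$. Each endpoint of the arc is passed by $k/2$ lines, so the cut belongs to $\CC$. Its trace depends only on the two gaps. If the gaps of two arcs are distinct and alternate, then the corresponding cuts cross, since each of the four regions contains a point of $\partial A$ for the same reason.

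\begin{lem}\label{lem:arc}
Every half-space of a skeleton of $A$ is the trace of a rigid edge of $\Sigma$ or of an arc.
\end{lem}

\begin{proof}
Let the half-space be the trace of $Q\in\CC$. Suppose first that $Q$ crosses no edge of $\Sigma$, and let $Y$ be given by Lemma~\ref{lem:vertex}, at a vertex $v$. If $A_v=1$ then $Y\in\CN$. If $A_v\ne1$ and $Y$ is not a single direction, then $Y$ crosses $gY$ for the element $g$ of Lemma~\ref{lem:chain}. This is impossible since a skeleton is nested. So $Y\in\CN$ in both cases. A flexible edge is represented by the arc across its rectangle, so we are done.

Now suppose that $Q$ crosses an edge $e$. Draw a path along the middle of the rectangle of $e$. It separates the side of $e$ lying in $Q$ from the side lying in $Q^c$. Let $v$ be an endpoint of $e$, let $D_0$ be the direction of $e$ at $v$, and put $E=D_0^c$. We show that the path can either be ended in a gap at $v$, or be continued into another edge $e'$ crossed by $Q$. In both cases it will divide the points of $E\cap\partial A$ that are not beyond $e'$, and the two sides of $e'$, in the same way as $Q$ does.

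In case (a) of Lemma~\ref{lem:local} this is part of the statement of that lemma.

In case (b) write $E=D_1\sqcup D_2$, where the side of $e$ lying in $Q$ continues into $D_1$. By Lemma~\ref{lem:uncross}(3), at most one of $D_1\setminus Q$ and $D_2\cap Q$ is essential. If neither is, end the path between $D_1$ and $D_2$. If, say, $D_2\cap Q$ is essential, then $Q$ crosses the edge $e'$ of $D_2$. Continue the path into $e'$. The side of $e'$ that is shared with $e$ lies in $Q^c$, as required.

In case (c) we may assume, exchanging $Q$ with $Q^c$ and $g$ with $g^{-1}$ if necessary, that $Q$ misses $\partial A_v$ and that the side of $e$ lying in $Q$ continues into $ge$. Put $U_j=gD_0\cup\dots\cup g^jD_0$. For $j\ge 1$ the pair $(U_j,E\setminus U_j)$ is a halving of $E$. By Lemma~\ref{lem:uncross}(3), the trace of $Q\cap E$ is comparable with the trace of every $U_j$. It does not contain them all, because $Q$ is closed and $g^{+\infty}\notin Q$. Let $j$ be least such that it is contained in $U_j$. Then it contains the trace of $U_{j-1}$. If it equals the trace of $U_j$, end the path between $g^je$ and $g^{j+1}e$. Otherwise $Q$ crosses $e'=g^je$, and we continue the path into $e'$. The same argument, applied to $e'$ at $v$, shows that the trace of $Q\setminus g^jD_0$ is contained in the half of the chain $(g^iD_0)_{i\ne j}$ entered by the side of $e'$ lying in $Q$. Since this trace meets $D_0$, that side continues into $g^{j-1}e$, as required.

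The cut $Q$ crosses only finitely many edges. So the process stops in both directions and produces an arc with the same trace as $Q$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:skel}]
By Lemma~\ref{lem:arc}, a skeleton is given by a set of orbits of rigid edges and a bounded number of orbits of arcs. No two of these arcs have alternating gaps. Put their projections to $\Theta$ in minimal position, allowing the endpoints to slide in their gaps. The projections are then simple and pairwise disjoint. A surface of bounded complexity, with boundedly many marked points on the boundary, has boundedly many such arc systems up to sliding and homeomorphisms fixing the boundary. This proves (1).

Call an arc system \emph{filling} if each complementary region is a disk or an annulus around an inner circle. A filling system together with all the rigid edges is a skeleton. Every skeleton can be enlarged to one of this form, one orbit at a time, and the intermediate splittings are skeleta. So it suffices to connect two filling systems, for which we use surgery as in~\cite{Hat}. Follow an arc of the second system from an endpoint to its first intersection with an arc $\beta$ of the first system. Surgering $\beta$ along this segment gives arcs $\beta',\beta''$ which bound a disk together with $\beta$ and pieces of gaps. Add $\beta',\beta''$ and then delete $\beta$, discarding inessential and repeated arcs. The system stays filling, because deleting $\beta$ only glues this disk to another region along one arc. The number of intersections with the second system decreases. When it reaches zero, add the second system and delete the remaining arcs of the first. This proves (2).
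\end{proof}

\section{Sliding the feet}\label{sect:feet}

\begin{defn}[Data at level $k$]
For a taut tree $S$ let $D_k(S)$ be the family of the trees $S_A$, where $A$ runs over the $k$--blocks, each taken up to $A$--equivariant homeomorphism. For $k\ge1$, two taut trees are \emph{$k$--similar} if they have the same $D_{k+1}$ and the same $k$--skeleta.
\end{defn}

Fix $k\ge1$, a taut tree $S$ and a $(k+1)$--block $B$. In this section feet and traces refer to $B$. A foot of weight $k$ is called a \emph{$k$--foot}. Let $T$ be the tree $S_B$ with the vertices of degree two erased and with all edges of length $1$. If $B$ is cyclic, we keep one orbit of vertices.

If $S'$ is $k$--similar to $S$, we identify $S'_B$ with $T$ by an equivariant homeomorphism. The $k$--feet of $B$ are the edges of a $k$--skeleton at the vertex fixed by $B$, so we can identify the $k$--feet in $S$ with those in $S'$. For a $k$--foot $p$ the point $\xi_p$ lies in the boundary of the $k$--block containing $B$. Hence in $S'$ the foot $p$ is attached at the projection of $\xi_p$ to $T$. Within a $k$--similarity class, $D_k(S')$ is determined by these attaching points, taken for all $B$.

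A \emph{placement} is a $B$--equivariant map $p\mapsto x_p$ from the set of all feet of $B$ in $S$ to $T$. Choosing orbit representatives, we identify the set of placements with $T^q$, where $q$ is bounded. Let $S(x)$ be the tree obtained from $S$ by reattaching each foot $p$ at $x_p$, and doing the same at all translates of $T$. A \emph{link} is a line joining two distinct feet. Put
\[
\CE(x)=\sum d_T(x_p,x_{p'}),
\]
where the sum is over the $B$--orbits of links, and $p,p'$ are the feet joined by the link. Let $\CM\subseteq T^q$ be the set where $\CE$ is minimal.

Each term of $\CE$ is convex. So $\CM$ is convex, and each term is affine on $\CM$. Orient the edges of $T/B$, and triangulate every cube $[0,1]^q$ of $T^q$ according to the order of the coordinates. Then $\CE$ is affine on each simplex, so $\CM$ is a subcomplex.

For a half-tree $H$ of $T$ let $P_H(x)$ be the cut consisting of $\partial H$ and the feet $p$ with $x_p\in H$. We only use half-trees bounded by \emph{generic} points, that is, by points which are neither vertices nor attaching points for the placements under discussion.

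\begin{lem}\label{lem:place}
The following hold:
\begin{enumerate}
\item A placement $x$ is in $\CM$ if and only if each $P_H(x)$ has the least weight among the cuts with its trace. In this case $\CE(x)\le Cn$.
\item If $x\in\CM$ then $S(x)$ is taut and $k$--similar to $S$.
\item If $S'$ is $k$--similar to $S$, then there is $x\in\CM$ such that every $k$--foot $p$ is attached in $S'$ at $x_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Integrate $c(P_H(x))$ as the boundary point of $H$ runs over $T/B$. The result is $\CE(x)$ plus a nonnegative constant, which comes from the lines in $\partial B$. For the placement given by $S$ itself, $P_H(x)$ is a half-space of an edge of $S_B$. By (T2) this is a lightest cut between two points of $\partial B$. So this placement minimizes the integrand everywhere, and the minimum is at most $n$. This proves (1).

By (1), if $x\in\CM$ then the edges of $S(x)$ in $T$ have the same weights as the edges of $S$ with the same traces. The edges outside the translates of $T$ keep their half-spaces. A geodesic that enters or leaves a translate of $T$ crosses a foot, which is lighter than every edge of $T$. Hence the lightest edges between two given points of $\partial F$ have the same weight in $S(x)$ as in $S$. This gives (T1) and (T2), and proves (2).

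For (3) let $x_p$ be the projection of $\xi_p$ to $T$ in $S'$. Then $P_H(x)=P^*$, where $P$ is a half-space of an edge of $S'_B$. By (T2), Lemma~\ref{lem:sat} and (1), we have $x\in\CM$.
\end{proof}

Consider the graph whose vertices are the feet and whose edges are the links. A \emph{cluster} is a component of this graph that contains a $k$--foot. The set $\CM$ is a product over the $B$--orbits of components. For a cluster $\Lambda$ we denote the corresponding factor by $\CM_\Lambda$, and we choose the orbit representatives that serve as its coordinates inside $\Lambda$.

\begin{prop}\label{prop:poly}
Let $\Lambda$ be a cluster. For every $p\in\Lambda$ the set $I_p=\{x_p\mid x\in\CM\}$ is isometric to an interval of $\mathbb R$. The set $\CM_\Lambda$ is a convex polyhedron with boundedly many faces in the product of these intervals. Moreover, one of the following holds:
\begin{enumerate}
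\item Each $I_p$ has length at most $Cn$.
\item All the $I_p$ are equal to the axis of a generator $h$ of a maximal cyclic subgroup of $B$, and $h$ has translation length at most $Cn$. The set $\CM_\Lambda$ is invariant under simultaneous translation of all coordinates, and modulo this translation its diameter is at most $Cn$. There is a \emph{twist} $\phi\in G$ that preserves the $k$--similarity class of $S$ and, in every tree of this class, moves the attaching points of the $k$--feet in $\Lambda$ by $h^{\pm1}$. It does not move those of the other orbits of $k$--feet, for $B$ or for any other $(k+1)$--block.
\end{enumerate}
\end{prop}

\begin{proof}
The set $I_p$ is convex. Suppose that it contains a tripod. Then there are $x^1,x^2,x^3\in\CM$ and pairwise disjoint half-trees $H_i$ with $x^i_p\in H_i$. Put $P_i=P_{H_i}(x^i)$, and let $P_i'$ be the part of $P_i$ outside the other two cuts. We have
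\[
c(P_1)+c(P_2)+c(P_3)\ge c(P_1')+c(P_2')+c(P_3')+c(P_1\cap P_2\cap P_3).
\]
Indeed, a line counted on the right leaves some $P_i$, and a line joining two of the four sets on the right leaves two of the $P_i$. Since $P_i'$ and $P_i$ have the same trace, Lemma~\ref{lem:place}(1) gives $c(P_1\cap P_2\cap P_3)=0$. But this cut contains $p$ and misses $\partial B$, and $c(p)>0$ because $k\ge 1$. This contradicts \eqref{eq:foot}. So $I_p$ is an interval.

The convex set $\CM_\Lambda$ is a union of simplices whose edge vectors have all coordinates in $\{0,\pm1\}$. Hence there are boundedly many possible directions for its facets, and so it has boundedly many faces.

The cluster $\Lambda$ is infinite, since otherwise the union of its feet would be a cut of weight zero, contrary to \eqref{eq:foot}. So its stabilizer $J\le B$ is nontrivial. The group $J$ has at most $q$ orbits of vertices in $\Lambda$. Hence it is generated by elements that move a given $p\in\Lambda$ by at most $2q$ links. By Lemma~\ref{lem:place}(1), these generators move $x_p$ by at most $Cn$, for every $x\in\CM$.

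If $J$ is not cyclic, then two of the generators do not commute. Their axes overlap in length at most the sum of their translation lengths, and $I_p$ is within $Cn$ of both axes. This gives (1).

If $J$ is cyclic, let $\langle h\rangle$ be the maximal cyclic subgroup of $B$ containing it. Since $h$ commutes with $J$, the rule $bp\mapsto bhp$, for $b\in B$ and $p\in\Lambda$, defines a $B$--equivariant permutation of the feet in $B\Lambda$. It does not change the $B$--orbit of the pair of feet joined by a link. So replacing $x_p$ by $hx_p$ for all $p\in\Lambda$ preserves $\CE$. Each $I_p$ is therefore $h$--invariant, and so it equals the axis of $h$. Translation along the axis commutes with $J$ and preserves $\CE$. The bound on the diameter follows from Lemma~\ref{lem:place}(1).

Finally, drag the attaching points of the feet in $\Lambda$ once around the loop $h$, keeping the rest of the graph $S/F$ fixed. This homotopy equivalence induces an automorphism $\phi$ that is the identity on $B$ and permutes the feet as above. The paths in $S_B/B$ traversed by the links are unchanged, so $\phi\in G$. The automorphism $\phi$ preserves the tree obtained from $S$ by collapsing $S_{\ge k+1}$, and hence it preserves the $k$--skeleta. For a $(k+1)$--block not conjugate to $B$, some representative of the outer class of $\phi$ fixes that block and all its feet. Since a $k$--foot is attached at the projection of any of its ends in the surrounding $k$--block, $\phi$ acts on the attaching points as claimed.
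\end{proof}

\section{Proofs of the main results}

\begin{rem}\label{rem:zero}
The loops $\w$ lie in the subgraph $S_{\ge1}/F$ of $S/F$. A homeomorphism between core subgraphs of two connected graphs of rank $N$ extends to a homotopy equivalence of the graphs. So two tuples differ by an automorphism as soon as the subgraphs covered by their loops are homeomorphic in a way that matches the loops. Also, the remaining edges can be attached to $S_{\ge1}/F$ in boundedly many ways. So the taut trees with a given $D_1$ lie in boundedly many $G$--orbits.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A tuple of length $n$ in the orbit is the expression of $\w$ in some minimal basis. Up to permuting and inverting the letters, it is determined by the $G$--orbit of the Cayley tree of that basis. A taut tree has boundedly many collapses. By Proposition~\ref{prop:taut} and Remark~\ref{rem:zero}, it therefore suffices to show that $\nu_1\le Cn^{2N-3}$, where $\nu_k$ is the number of $G$--orbits of the data $D_k(S)$.

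Let $\chi_k\le0$ be the Euler characteristic of $S_{\ge k}/F$, which does not depend on $S$. We have $\nu_k=1$ and $\chi_k=0$ for $k>n$. Moreover, $\nu_k=\nu_{k+1}$ for all but at most $3N-3$ values of $k$.

Fix $k\ge1$ and the data $D_{k+1}$. The groups $G_A$ fix $D_{k+1}$, and each of them changes only the skeleta of the conjugates of $A$. By Proposition~\ref{prop:skel}(1), up to the action of these groups there are boundedly many $k$--similarity classes with the given $D_{k+1}$.

Fix one such class, and let $r$ be the number of $F$--orbits of $k$--feet of $(k+1)$--blocks. Suppose that $S_{\ge k}/F$ has $a$ edges of weight $k$ and $b$ vertices outside $S_{\ge k+1}/F$. These vertices have degree at least two in $S_{\ge k}/F$, so
\[
r\le 2a-2b=2(\chi_{k+1}-\chi_k).
\]
By Lemma~\ref{lem:place}(3) and Proposition~\ref{prop:poly}, after applying twists we may assume that each of the $r$ attaching points lies in a fixed segment of length at most $Cn$. The data $D_k$ are determined by the open cells containing these points, together with the order of their images along the edges of the graphs $T/B$. This leaves at most $Cn^r$ possibilities. Hence
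\begin{equation}\label{eq:step}
\nu_k\le C\,n^{2(\chi_{k+1}-\chi_k)}\,\nu_{k+1}.
\end{equation}

If $\chi_1=0$, this shows that $\nu_1$ is bounded. Otherwise consider the largest $k$ with $\chi_k<0$. All the $(k+1)$--blocks are then cyclic. If $r>0$, choose one $k$--foot $p$, of a block $B$. The tree $T$ is a copy of $\mathbb R$, and we may choose the identification of $S'_B$ with $T$ so that $p$ is attached at a prescribed vertex. Twisting only the other clusters, we get at most $Cn^{r-1}$ possibilities. So for this $k$ the exponent in \eqref{eq:step} can be lowered by one, and this is also true if $r=0$. Since $\chi_1\ge1-N$, multiplying the estimates gives $\nu_1\le Cn^{-2\chi_1-1}\le Cn^{2N-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Trivial classes are compared directly and discarded. We apply the first stage of Whitehead's algorithm to both inputs, which takes quadratic time. If the minimal lengths differ, the answer is negative. So assume that both inputs are minimal, of length $n$.

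A \emph{state} is a connected graph of rank $N$, without vertices of degree less than three, together with a tuple of immersed loops. The two inputs are states whose graphs are roses. We use two kinds of operations.

A \emph{local move} collapses a non-loop edge or blows up a vertex.

A \emph{slide} is specified by a connected subgraph, a set of half-edges attached to it, an edge of the subgraph at each of these half-edges, one distinguished half-edge, and an ordering of the oriented edges of the subgraph. In the first step, the chosen half-edges move simultaneously across the chosen edges. In each further step, they all move across one more edge of the subgraph, without backtracking. A step is allowed only if the total length of the tightened loops does not change. If several steps are allowed, any one is taken. Let $M=C_1n$, where $C_1$ is large in terms of $N$. If the slide gets stuck in fewer than $2M$ steps, we return its last state. Otherwise we return a state, among the first $M$, for which the next $M$ edges crossed by the distinguished half-edge form the lexicographically least word.

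Each state admits boundedly many operations. An operation multiplies the length by at most a bounded factor, and on a state of length $O(n)$ it takes time $O(n^2)$. The algorithm applies to each input all sequences of at most $C_2$ operations, where $C_2$ is large in terms of $N$. It answers positively if and only if two resulting states, one from each input, match in the sense of Remark~\ref{rem:zero}. This takes time $O(n^2)$. All operations are homotopy equivalences, so a positive answer is correct.

Conversely, suppose that the inputs are equivalent. We view them as two minimal bases for the same $\w$. By Proposition~\ref{prop:taut}, boundedly many local moves turn them into taut trees $S,S'$. Applying an element of $G$ to a tree does not change its state. So it suffices to prove the following for $k\ge1$: if $D_{k+1}(S)=D_{k+1}(S')$, then boundedly many operations on each tree produce taut trees whose data $D_k$ agree up to $G$.

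\smallskip
\emph{Step 1: reaching a face.} Let $\Lambda$ be a cluster of a $(k+1)$--block $B$. We claim that boundedly many operations take $S$ to some $S(x)$ with $x\in\CM$, where $x$ is a vertex of the triangulation and its $\Lambda$--coordinates lie in any prescribed face of $\CM_\Lambda$.

Moving feet a bounded distance in $T$ takes boundedly many local moves. So we may start at a vertex of the triangulation. Let $L$ be the line of translations in case (2) of Proposition~\ref{prop:poly}, and let $L=0$ in case (1). Take an edge of the triangulation of $\CM_\Lambda$ at the current point that is not parallel to $L$. Since the sets $I_p$ are intervals, the slide starting with this edge is forced to follow a straight ray. It gets stuck after at most $Cn$ steps, less than one step before the ray leaves $\CM_\Lambda$. Local moves then lead to a vertex of the smallest simplex containing the exit point. In this way we can pass from the interior of a face that is not minimal to a smaller face, and from a minimal face to any adjacent minimal face. There are boundedly many faces, so the claim follows.

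\smallskip
\emph{Step 2: matching the skeleta.} By Proposition~\ref{prop:skel}, the graph of $G_A$--orbits of skeleta of $A$ is connected and has bounded size. So it suffices to realize the removal or the addition of one orbit of edges, without changing $D_{k+1}$ or the other $k$--skeleta. For a removal, collapse the corresponding edges of $S$. The tree stays taut because the vertex groups of the skeleton are still the $(k+1)$--blocks.

For an addition, apply Lemma~\ref{lem:vertex} to the family $\CN$ given by the edges of weight $k$ in $S_A$. The new edge is the trace of some $Y\in\CC$ that is a finite union of directions at a vertex $v$. If $A_v=1$, blow up $S$ along $Y$. Otherwise $A_v$ is a $(k+1)$--block $B$, and $Y$ is a finite union of feet of $B$. Choose $Y$ minimal with its trace on $\partial A$.

For $g\in B\setminus\{1\}$ the traces of $Y$ and $gY$ are nested, and hence disjoint. So $Y\setminus gY\in\CC$ has the same trace as $Y$, and $Y\cap gY=\emptyset$ by minimality. Next, the feet in $Y$ are connected by links inside $Y$. Indeed, a connected piece containing a $k$--foot $p$ already has weight $k$, so the rest has weight zero, is not essential, and is empty by minimality. Every cut $Z$ with $p\subseteq Z\subseteq Y$ has weight at least $k=c(Y)$. So, exactly as in Lemma~\ref{lem:sat}, moving all the feet in $bY$ to $x_{bp}$, for all $b\in B$, does not increase the weight of any $P_H(x)$. Thus there are points of $\CM$ at which all the links inside $Y$ have length zero. These points form a face, since the lengths of links are affine and nonnegative on $\CM$. Move to this face by Step~1. All the feet in $Y$ are now attached at one vertex, and we blow up along $Y$. In both cases the new edge has weight $k$ and splits $\partial A$, so the tree stays taut.

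\smallskip
\emph{Step 3: matching the attaching points.} We may now assume that $S$ and $S'$ are $k$--similar. Fix a $(k+1)$--block $B$, and let $\Pi$ be the projection of $\CM$ to the coordinates given by the $k$--feet. By Lemma~\ref{lem:place}(2) and (3), the polyhedron $\Pi$ is the same whether it is constructed from $S$ or from $S'$. Choose a minimal face $\Pi_0$ of $\Pi$. By Step~1 we can move both trees so that their attaching points lie in $\Pi_0$.

The face $\Pi_0$ is an affine space whose directions are spanned by the translations of the clusters of type (2) in Proposition~\ref{prop:poly}. These vectors have disjoint supports and entries in $\{0,\pm1\}$. So up to sign they are determined by $\Pi_0$, and they are the same for $S$ and $S'$. For each of them, perform the corresponding slide in both trees, with the same distinguished $k$--foot and the same ordering of edges. Such a slide never gets stuck. The distinguished foot reads a periodic word whose least period is the loop $h$, of length less than $M$. Its final position is therefore the same in the two trees, up to a power of $h$. After applying twists, all the attaching points agree. Doing this for each conjugacy class of $B$ gives $D_k(S)=D_k(S')$ up to $G$.

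\smallskip
Only boundedly many values of $k$ require any operations. At the end the data $D_1$ agree up to $G$, and the algorithm answers positively.
\end{proof}

\begin{rem}\label{rem:sharp}
The following example shows that the exponent in Theorem~\ref{thm:A} is optimal for a single word. Let $a,x_1,\dots,x_{N-1}$ be a basis. Take a cyclic sequence of the letters $x_i^{\pm1}$ in which every ordered pair of such letters occurs exactly twice consecutively. For each pair, insert $a^{\ell}$ in one occurrence and $a^{-\ell}$ in the other. In the Whitehead graph of the resulting word, each $x_i^{\pm1}$ is joined only to $a$ and $a^{-1}$, equally often. For large $\ell$ a minimum cut between any letter and its inverse is therefore given by that letter alone, so the word is minimal. The automorphisms $x_i\mapsto a^{s_i}x_ia^{t_i}$ with $s_1=0$ and $|s_i|,|t_i|<\ell/2$ preserve its length. They produce on the order of $\ell^{2N-3}$ distinct cyclic words.
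\end{rem}

\begin{rem}
Although there can be many minimal bases, they occupy a small part of $FS_N$. Suppose that $\w$ is not elliptic in any free splitting, and let $k\ge 1$ be the least value of $\kappa$. Then $F$ itself is a $k$--block. Propositions~\ref{prop:taut} and~\ref{prop:skel} give a set of at most $C$ vertices of $FS_N$ such that every minimal basis, after applying an element of $G$, spans a simplex together with one of them.
\end{rem}

\end{document}
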